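\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bounded subharmonic weights and proper pseudoholomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q65, 32H35, 32U05, 53A10}

\begin{abstract}
We prove that a proper pseudoholomorphic disc passes through every point of an almost complex Stein manifold of any dimension $n\ge 2$. The proof rests on an approximate solution of the Riemann--Hilbert problem in arbitrary almost complex manifolds. This also gives the Poletsky--Rosay disc formula in all dimensions, and complete bounded minimal surfaces in all Riemannian manifolds of even dimension at least four.
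\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems describe the abundance of holomorphic discs in complex manifolds. The first, due to F.~Forstneri\v c and J.~Globevnik \cite{FG,Gl}, provides a proper disc through each point of a Stein manifold of dimension at least two. The second, due to E.~Poletsky \cite{Po} for domains in $\C^n$ and to J.-P.~Rosay \cite{Ro} for general manifolds, computes the largest plurisubharmonic minorant of a function from its averages over boundaries of discs. Both rest on the approximate Riemann--Hilbert problem. Given a disc $f$ and discs $g(\zeta,\cdot)$ centered at its boundary points $f(\zeta)$, one seeks a disc which is close to $f$ inside and follows the curve $g(\zeta,\zeta^N)$ on the boundary.

The classical solutions use holomorphic functions on the target, which a non-integrable structure does not provide. In complex dimension two, almost complex versions of the two theorems were obtained by B.~Coupet, A.~Sukhov and A.~Tumanov \cite{CST} and by U.~Kuzman \cite{Ku}. To our knowledge, both have remained open in higher dimension. The purpose of this paper is to prove them in all dimensions.

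We start from the work of K.~Diederich and A.~Sukhov \cite{DS}. They compute the Levi form as a Laplacian along discs, reduce it to the standard Levi form by normalizing coordinates, and so construct bounded strictly plurisubharmonic exhaustion functions. Their normalization gives the small discs which we attach. A bounded strictly plurisubharmonic function is also what makes the attachment possible. The linearized Cauchy--Riemann operator of the problem has coefficients of size $N$. But the restriction of $|\zeta|^2+|w|^2$ to the curve $w=\zeta^N$ is bounded, and its Laplacian controls the square of these coefficients. Used as a weight, it gives a right inverse whose norm does not depend on $N$.

Sections 2 and 3 contain the equations and the small discs. In Section 4 we solve the approximate Riemann--Hilbert problem for bordered Riemann surfaces, with no assumption on the manifold or on the size of the discs (Theorem \ref{RH}).\smallskip

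In Section 5 we construct proper curves in every manifold having an exhaustion function with two positive Levi eigenvalues (Theorem \ref{proper}). This covers Stein manifolds and the Levi convex domains of \cite{DS}.\smallskip

The second application is the disc formula for plurisubharmonic envelopes (Theorem \ref{poletsky}).\smallskip

The last section gives complete bounded pseudoholomorphic curves (Theorem \ref{complete}) and, through twistor spaces, complete bounded minimal surfaces (Corollary \ref{minimal}).

\section{Pseudoholomorphic curves}

Let $(M,J)$ be a $C^\infty$ almost complex manifold of complex dimension $n$. We fix a Hermitian metric on $M$. We also fix a proper smooth embedding of $M$ in a Euclidean space, which gives a meaning to $|p-q|$ for $p,q\in M$.

Throughout, $S$ is a compact connected domain with real analytic boundary $bS$ in an open Riemann surface $R$, and $S^\circ$ is its interior. Every compact connected bordered Riemann surface is of this form. By \cite{GN} there is a holomorphic immersion $z:R\to\C$. We use it as a local coordinate everywhere, and we also write $z$ for a point of $R$. A {\it $J$-curve} is a $J$-holomorphic map from a neighborhood of $S$ to $M$. If $S$ is the closed unit disc $\overline\D$, we call it a {\it $J$-disc}.

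We fix a finite set $Z\subset S^\circ$, possibly empty, and an integer $m\geq1$. Two maps have {\it the same jets} if their $m$-jets agree on $Z$. Let $\sigma$ be a holomorphic function on $R$ with zeros of order $m+1$ on $Z$ and no other zeros.

We use the standard interior regularity theory \cite{MS,Si}. A $J$-holomorphic map of class $W^{1,4}$ is smooth, and a family of such maps which is smooth with values in $W^{1,4}$ is jointly smooth. Locally uniform convergence of $J$-holomorphic maps implies convergence of all derivatives.

Let $J'$ be a linear complex structure on $\C^n$ close to the standard one $J_{st}$. A real linear map $a\,dz+b\,d\bar z$ from $\C$ to $(\C^n,J')$ is complex linear if and only if $b+Q\bar a=0$. Here the matrix $Q$ depends smoothly on $J'$ and vanishes for $J'=J_{st}$. So in suitable local coordinates, $J$-holomorphic maps are the solutions of
\begin{equation}\label{CR}
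u_{\bar z}+Q(u)\overline{u_z}=0 .
\end{equation}

We need a version of (\ref{CR}) along a given map. Let $F$ be a smooth map from a neighborhood of a compact set $K\subset R\times\C$ to $M$, and suppose that the complex bundle $F^*TM$ is trivialized. Put $E(k,\xi)=\exp_{F(k)}\xi$ for small $\xi\in\C^n$. Let $\gamma(z)=(z,w(z))$ be a smooth graph contained in $K$, and consider maps $u=E(\gamma,\xi)$ with $\xi=\xi(z)$. Composing $du$ with the inverse of $d_\xi E$, we see that $u$ is $J$-holomorphic if and only if
$$\xi_{\bar z}+Q(\gamma,\xi)\overline{\xi_z}+P(\gamma,\xi)\,d\gamma=0 .$$
Here $Q$ and $P$ are smooth and independent of $\gamma$, the last term is real linear in $d\gamma$, and $Q(k,0)=0$. Substitute $\xi=\sigma v$ and divide by $\sigma$. The equation becomes
\begin{equation}\label{eq}
v_{\bar z}+Av+h+\NN(v)=0,
\end{equation}
where $h=\sigma^{-1}P(\gamma,0)d\gamma$, the term $Av$ is real linear in $v$, and $\NN(0)=0$. Put $\mu=1+|d\gamma|$. Taylor's formula gives
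\begin{equation}\label{Ah}
|A|\le C\mu,\qquad |\sigma h|\le C\,|\bar\partial_J(F\circ\gamma)|,
\end{equation}
where $\bar\partial_J$ is the antilinear part of the differential. For uniformly small $v_1,v_2$ it also gives
\begin{equation}\label{N}
|\NN(v_1)-\NN(v_2)|\le C\sum_{i=1}^2\Big(|v_i|\,|d(v_1-v_2)|+(|dv_i|+\mu|v_i|)\,|v_1-v_2|\Big).
\end{equation}
The constant $C$ does not depend on $\gamma$. The division by $\sigma$ is harmless because all terms other than $h$ vanish at $\xi=0$. It only makes the coefficients discontinuous on $Z$.

\section{Levi form and small discs}

The {\it Levi form} of a $C^2$ function $\tau$ is $L_\tau(p;t)=-d(d\tau\circ J)(t,Jt)$, where $t\in T_pM$. It is a Hermitian form in $t$. If $u$ is a $J$-disc with $u(0)=p$ and $du_0(1)=t$, then $L_\tau(p;t)=\Delta(\tau\circ u)(0)$. In any local coordinates
\begin{equation}\label{levi}
L_\tau(p;t)=D^2\tau(t,t)+D^2\tau(Jt,Jt)+O(|d\tau|\,|t|^2).
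\end{equation}
At a regular point of $\tau$ we put $H_p\tau=\ker d\tau_p\cap J\ker d\tau_p$.

We use the following normalization from \cite[Section 3]{DS}, where the coordinate change is attributed to E.~Chirka. Take coordinates $x$ centered at $p$ with $Q(0)=0$. There is a unique change $x\mapsto x+\sum\phi_{kj}x_k\bar x_j$ after which
$$Q(x)=B(\bar x)+O(|x|^2),$$
with $B$ complex linear in $\bar x$. In the new coordinates, the Levi form at $p$ of every function equals its Levi form for $J_{st}$.

The next lemma is a uniform version of a known construction; compare \cite{IR}.

\begin{lemma}\label{discs}
Let $K\subset M$ be compact. For all small $r>0$ there are $J$-holomorphic maps $g_{p,t,r}:2\D\to M$, depending smoothly on $p\in K$ and on a unit vector $t\in T_pM$, such that $g_{p,t,r}(0)=p$ and
\begin{equation}\label{small}
g_{p,t,r}(w)=\exp_p\big(rwt+O(r^2)\big)
\end{equation}
in $C^1(\overline\D)$. If a smooth function $\tau$ has no critical points on $K$, the maps can be chosen so that for $t\in H_p\tau$ and $|w|\le1$
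\begin{equation}\label{rise}
\tau(g_{p,t,r}(w))=\tau(p)+r^2|w|^2\big(\tfrac14L_\tau(p;t)+O(r)\big).
\end{equation}
All estimates are uniform in $p$ and $t$.
\end{lemma}

\begin{proof}
Normalize the exponential chart at $p$. By uniqueness, the resulting chart, with values in $T_pM$, depends smoothly on $p$. Let $T$ be the Cauchy--Green transform on $2\D$, corrected by an affine holomorphic function so that $Th$ and $(Th)_w$ vanish at $0$. For bounded $a\in T_pM$ and small $r$, the implicit function theorem in $C^{2,1/2}(2\overline\D)$ solves
$$x+T\big(Q(rx)\overline{x_w}\big)=tw+raw^2,$$
with smooth dependence on all parameters. The map $g=rx$ satisfies (\ref{CR}), $g(0)=0$ and $dg_0=rt\,dw$. Differentiating in $r$ at $r=0$, we get
$$x=tw+r(aw^2+b\bar w^2)+O(r^2),\qquad b=-\tfrac12B(\bar t)\bar t .$$
This proves (\ref{small}).

In the normalized chart
$$\tau(x)=\tau(p)+2\Re\lambda(x)+2\Re q(x)+\tfrac14L_\tau(p;x)+O(|x|^3),$$
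where $\lambda\ne0$ is complex linear and $q$ is complex quadratic. Choose $a=a(p,t)$ orthogonal to $\ker\lambda$ with $\lambda(a)+\overline{\lambda(b)}+q(t)=0$. If $\lambda(t)=0$, then
$$\tau(g(w))-\tau(p)-\tfrac14r^2L_\tau(p;t)|w|^2$$
is $O(r^3)$ in $C^2(\overline\D)$. It vanishes at $0$ together with its differential, so it is $O(r^3|w|^2)$.
\end{proof}

The directions of the discs will be chosen as follows.

\begin{lemma}\label{select}
Let $q$ be a continuous Hermitian form on a Hermitian vector bundle over a finite disjoint union of circles and closed arcs. If $q$ has a positive eigenvalue in every fiber, then $q(t)>0$ for some smooth unit section $t$.
\end{lemma}

\begin{proof}
Such sections exist locally. In each fiber, the set of unit vectors with $q>0$ deformation retracts onto the unit sphere of a nonzero complex subspace, so it is path connected. Cut the base into small arcs. Near each cut point, join the two adjacent local sections along a path in this set. Then smooth the result.
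\end{proof}

\section{Bounded subharmonic weights and the Riemann--Hilbert problem}

There is a holomorphic function $\zeta$ on a two-sided collar of $bS$ which maps each component of the collar biholomorphically onto an annulus, with $S$ given by $|\zeta|\le1$. Let $\pi$ be the radial projection of the collar onto $bS$. Let $\nu$ be a smooth function near $S$ which is positive on $S^\circ$ and equals $-\log|\zeta|$ near $bS$. Our main tool is the following theorem.

\begin{theorem}\label{RH}
Let $f$ be a $J$-curve and let $c>0$. Let $g:bS\times\{|w|<e^{2c}\}\to M$ be a smooth map which is $J$-holomorphic in $w$ and satisfies $g(z,0)=f(z)$. Then for all large integers $N$ there are $J$-curves $f_N$, with the same jets as $f$, such that for $z\in S$
\begin{align*}
|f_N(z)-f(z)|&\le CN^{-1/2}&&\text{if }\nu(z)\geq N^{-1/2},\\
|f_N(z)-g(\pi(z),\zeta(z)^N)|&\le CN^{-1/2}&&\text{if }\nu(z)\le N^{-1/2}.
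\end{align*}
The constant $C$ does not depend on $N$.
\end{theorem}

The first step is a linear estimate. It rests on the Carleman--H\"ormander inequality \cite{Ho}. Bounded weights with large Hessian are familiar from the $\bar\partial$-Neumann problem; see D.~Catlin \cite{Ca}.

For small $s>0$ put $S_s=\{\nu>-s\}$ and $\delta=\nu+s$. Define Banach spaces $X$ and $Y$ of $\C^n$-valued functions on $S_s$ by the norms
$$\|h\|_Y=\|\delta h\|_{L^2}+\|\delta^{3/2}h\|_{L^4},\qquad
\|v\|_X=\|v\|_{L^2}+\|\delta v\|_{L^\infty}+\|dv\|_Y .$$
Since $\int\delta^2|v|^4\le\|\delta v\|_{L^\infty}^2\|v\|_{L^2}^2$, we have
\begin{equation}\label{XY}
\|v/\delta\|_Y\le2\|v\|_X .
\end{equation}

\begin{lemma}\label{linear}
Let $A$ be a measurable field of real linear endomorphisms of $\C^n$ on $S_s$. Suppose that for some smooth function $\psi$ and some constant $\Lambda$
$$|\psi|\le\Lambda,\qquad 1+|A|^2\le\Lambda\,\Delta\psi,\qquad \delta|A|\le\Lambda .$$
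Then $D=\partial_{\bar z}+A:X\to Y$ has a linear right inverse whose norm is bounded in terms of $\Lambda$, uniformly in $s$.
\end{lemma}

\begin{proof}
Put $\Psi=16\Lambda\psi$. For $\phi\in C_0^\infty(S_s,\C^n)$, integration by parts gives
$$\int|\phi_z|^2e^{\Psi}=\int|(e^\Psi\phi)_{\bar z}|^2e^{-\Psi}+\frac14\int\Delta\Psi\,|\phi|^2e^\Psi\ \ge\ 4\int(1+|A|^2)|\phi|^2e^\Psi .$$
The formal adjoint of $D$ for the real unweighted $L^2$ product is $D^*\phi=-\phi_z+A^t\phi$. In $L^2(e^\Psi)$, the norm of $A^t\phi$ is therefore at most half the norm of $\phi_z$. Since $|\Psi|\le16\Lambda^2$, we obtain
$$\|\phi\|_{L^2}+\|\phi_z\|_{L^2}\le C\|D^*\phi\|_{L^2}.$$
Moreover $\|\phi_{\bar z}\|_{L^2}=\|\phi_z\|_{L^2}$. Hardy's inequality along the radii of the collar now gives
$$\|\phi/\delta\|_{L^2}\le C\|D^*\phi\|_{L^2}.$$
By duality, $Dv=h$ has a weak solution with $\|v\|_{L^2}\le C\|\delta h\|_{L^2}$. We take the solution of least $L^2$ norm, which is linear in $h$.

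Cover $S_s$ by discs $B$ of radius comparable to $\delta$. Choose them so that the discs $2B$ lie in $S_s$ and have bounded overlap, and so that $\delta$ is comparable to the radius on each $2B$. After rescaling $2B$ to unit size, the coefficient of $D$ is bounded, because $\delta|A|\le\Lambda$. The interior $W^{1,2}$ and $W^{1,4}$ estimates for $\partial_{\bar z}$ and the Sobolev embeddings give
\begin{align*}
\|\delta\,dv\|_{L^2(B)}&\le C\big(\|v\|_{L^2(2B)}+\|\delta h\|_{L^2(2B)}\big),\\
\|\delta v\|_{L^\infty(B)}+\|\delta^{3/2}dv\|_{L^4(B)}&\le C\big(\|v\|_{L^2(2B)}+\|\delta^{3/2}h\|_{L^4(2B)}\big).
\end{align*}
Sum the squares of the first inequalities and the fourth powers of the second. This yields $\|v\|_X\le C\|h\|_Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RH}]
Let $\operatorname{ret}$ be a smooth retraction of a tubular neighborhood of $M$ onto $M$. Let $0\le\chi\le1$ be a cut-off function equal to $1$ near $bS$ and supported in a thin collar away from $Z$. Put
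$$F(z,w)=\operatorname{ret}\big(f(z)+g(\pi(z),\chi(z)w)-f(\pi(z))\big)$$
in this collar, and $F(z,w)=f(z)$ elsewhere. If the collar is thin enough, $F$ is smooth near $K=\overline{S_{s_0}}\times\{|w|\le e^c\}$ for some $s_0>0$. We have $F(z,0)=f(z)$, and $F=g$ over $bS$. The complex bundle $F^*TM$ is trivial near $K$, since $K$ has the homotopy type of a graph.

Consider $\gamma(z)=(z,w(z))$ with $w=\chi\zeta^N$ on $S_{c/N}$. Then $|w|\le e^{-N\nu}$ and $|dw|\le CNe^{-N\nu}$. The antilinear part of $d_zF$ vanishes for $w=0$, and that of $d_wF$ vanishes for $\nu=0$. The function $w$ is holomorphic in a fixed neighborhood of $bS$. Hence
$$|\bar\partial_J(F\circ\gamma)|\le C(1+N|\nu|)e^{-N\nu},$$
and the left side vanishes in a fixed neighborhood of $Z$.

We solve (\ref{eq}) in the space $X$ with $s=2c/N$, setting $A$, $h$ and $\NN$ equal to zero outside $S_{c/N}$. By (\ref{Ah}) we have $|h|\le Ce^{-N\delta/2}$. Therefore
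\begin{equation}\label{error}
\|h\|_Y\le CN^{-3/2}.
\end{equation}
Furthermore $\mu\le C(1+Ne^{-N\nu})\le C/\delta$. Take the weight
$$\psi=|z|^2+e^{-2N\nu}.$$
It is bounded on $S_{2c/N}$ independently of $N$. Near $bS$ the function $\nu$ is harmonic without critical points. Away from $bS$ the second derivatives of $e^{-2N\nu}$ are exponentially small. So for large $N$
$$\Delta\psi\geq C^{-1}(1+N^2e^{-2N\nu}).$$
Thus Lemma \ref{linear} applies with $\Lambda$ independent of $N$. Let $G$ be the right inverse which it provides.

On $S_{c/N}$ we have $\delta\geq c/N$, hence $|v|\le CN\|v\|_X$ there. By (\ref{N}) and (\ref{XY}),
$$\|\NN(v_1)-\NN(v_2)\|_Y\le CN\big(\|v_1\|_X+\|v_2\|_X\big)\|v_1-v_2\|_X$$
whenever $N\|v_1\|_X$ and $N\|v_2\|_X$ are small. Together with (\ref{error}), this shows that for a suitable constant $C_1$ and large $N$ the map
$$v\mapsto-G(h+\NN(v))$$
sends the ball $\|v\|_X\le C_1N^{-3/2}$ into itself, with Lipschitz constant $O(N^{-1/2})$. Its fixed point $v$ solves (\ref{eq}) and satisfies $|v|\le CN^{-1/2}$ on $S_{c/N}$.

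The map $f_N=E(\gamma,\sigma v)$ is $J$-holomorphic and of class $W^{1,4}$ on $S_{c/N}$, hence smooth. Near $Z$ we have $|f_N-f|\le C|\sigma|$, so the jets agree. Finally, $|f_N-F\circ\gamma|\le CN^{-1/2}$, and $F\circ\gamma$ satisfies both estimates of the theorem.
\end{proof}

Lemma \ref{linear} also gives the general position statements which we need. For discs, results of this kind are due to A.~Sukhov and A.~Tumanov \cite{ST}. We write $f'=\partial f/\partial\Re z$ and regard it as a map to $TM$.

\begin{lemma}\label{general}
Let $f$ be a $J$-curve and let $Z'\subset S\setminus Z$ be finite. There is a smooth finite dimensional family of $J$-curves $f_t$ with the same jets, such that $f_0=f$ and $t\mapsto(f_t'(z))_{z\in Z'}\in(TM)^{Z'}$ is a submersion. Moreover, each of the following can be achieved by an arbitrarily $C^1$-small change of $f$ among $J$-curves with the same jets:
\begin{itemize}
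\item[(i)] $f(bS)$ avoids a given compact submanifold of real codimension at least $2$;
\item[(ii)] $f$ is transverse to a given closed real hypersurface which is disjoint from $f(Z)$;
\item[(iii)] $f'(S)$ avoids a given complex subbundle $V\subset TM$ of complex corank at least $2$, provided that $f'(Z)$ does;
\item[(iv)] $f$ embeds $S$, provided that $n\ge3$ and that $f$ is an immersion which is injective on $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Use (\ref{eq}) with $F(z,w)=f(z)$ and $w\equiv0$ on a fixed $S_s$. Then $h=0$. The left side is a smooth map from a neighborhood of $0$ in $W^{1,4}(S_s)$ to $L^4(S_s)$. Its derivative at $0$ is $D=\partial_{\bar z}+A$, with $A$ bounded. Every such operator has a bounded right inverse: extend the data by zero to $S_{2s}$ and apply Lemma \ref{linear} with $\psi=|z|^2$. So every finite dimensional subspace of $\ker D$ is tangent to a smooth family of solutions.

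We claim that $(v,v_z)$ can be prescribed on $Z'$ for $v\in\ker D$. The coefficient $A$ is smooth near $Z'$. Solving for Taylor coefficients, we find a smooth $v_0$ with the prescribed values such that $Dv_0$ and its first derivatives vanish on $Z'$. Let $\sigma_1$ be holomorphic with double zeros on $Z'$ and no other zeros. The operator $\sigma_1^{-1}D\sigma_1$ is again $\partial_{\bar z}$ plus a bounded coefficient. Hence $D(\sigma_1v_1)=-Dv_0$ for some $v_1\in W^{1,4}$, and $v=v_0+\sigma_1v_1$ proves the claim. The first assertion follows.

By compactness, we can add parameters until the evaluation is a submersion at all points of a given compact subset of $S\setminus Z$, or at all pairs in a compact set of pairs of distinct such points. Now (i)--(iii) follow from Sard's theorem, since the conditions already hold near $Z$. In (iv), no double points arise near the diagonal or near $Z\times Z$. The remaining ones are removed by Sard's theorem, because $4<2n$.
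\end{proof}

\section{Proper curves and Stein structures}

An {\it exhaustion function} is a proper function $\rho:M\to\R$ which is bounded below. The manifold $(M,J)$ is {\it Stein} if it has a $C^2$ exhaustion function with positive definite Levi form.

\begin{theorem}\label{proper}
Let $\rho$ be a $C^2$ exhaustion function on $(M,J)$ whose Levi form has at least two positive eigenvalues at each point of $\{\rho>c\}$. Let $f$ be a $J$-curve with $\rho\circ f>c$ on $bS$. Then $f$ is a locally uniform limit on $S^\circ$ of proper $J$-holomorphic maps $S^\circ\to M$ with the same jets. If $df\neq0$ on $Z$, these maps can be chosen to be immersions. If in addition $n\geq3$ and $f$ is injective on $Z$, they can be chosen to be embeddings.
\end{theorem}

For integrable $J$ this is a theorem of B.~Drinovec Drnov\v sek and F.~Forstneri\v c \cite{DF}. We follow the scheme of \cite{FG,DF}: the boundary is lifted step by step, and $\rho$ is modified in order to pass a critical level.

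Let $\tau$ be a function on $M$. We say that $f$ can be {\it lifted to} $\{\tau>b\}$ if for every compact $K\subset S^\circ$ and every $\eps>0$ there is a $J$-curve $\tilde f$ with the same jets such that
$$\tau\circ\tilde f>b\ \text{ on }bS,\qquad \tau\circ\tilde f>\tau\circ f-\eps\ \text{ on }S,\qquad|\tilde f-f|<\eps\ \text{ on }K.$$

\begin{lemma}\label{lift}
Let $\tau$ be a smooth exhaustion function. Suppose that on $\{a\le\tau\le b\}$ it has no critical points and its Levi form has at least two positive eigenvalues. Then every $J$-curve with $\tau\circ f>a$ on $bS$ can be lifted to $\{\tau>b\}$.
\end{lemma}

\begin{proof}
The hypotheses hold on $K'=\{a\le\tau\le b'\}$ for some $b'>b$. The complex hyperplane $H_p\tau$ meets every complex $2$-plane nontrivially. So there is $\kappa>0$ such that $L_\tau(p;t)-\kappa|t|^2$ has a positive eigenvalue on $H_p\tau$ for all $p\in K'$. Apply Lemma \ref{discs} on $K'$, and fix $r$ so small that the term $O(r)$ in (\ref{rise}) is at most $\kappa/8$ in absolute value. Put $\kappa'=\kappa r^2/8$. This number does not depend on $f$.

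Choose a finite union $I\subset bS$ of closed arcs and circles on which $\tau\circ f<b'$ and whose interior contains $bS\cap\{\tau\circ f\le b\}$. Let $0\le\chi\le1$ be a smooth function equal to $1$ on the latter set and supported in the interior of $I$. Lemma \ref{select} gives unit vectors $t(z)\in H_{f(z)}\tau$, $z\in I$, with $L_\tau(f(z);t(z))>\kappa$. Put
$$g(z,w)=g_{f(z),t(z),r}(\chi(z)w)$$
for $z\in I$, and $g(z,w)=f(z)$ on the rest of $bS$. Then
$$\tau(g(z,w))\geq\tau(f(z))+\kappa'\chi(z)^2|w|^2,\qquad |w|\le1 .$$
The curves of Theorem \ref{RH} therefore satisfy $\tau\circ f_N\geq\tau\circ f-o(1)$ on $S$. For large $N$ they also satisfy
$$\min_{bS}\tau\circ f_N>\min\big\{b,\ \min_{bS}\tau\circ f+\kappa'/2\big\}.$$
They converge to $f$ on compact subsets of $S^\circ$. At most $1+2(b-a)/\kappa'$ such steps complete the lifting.
\end{proof}

\begin{lemma}\label{critical}
In the setting of Theorem \ref{proper}, suppose that $\rho$ is a smooth Morse function with distinct critical values. Then $f$ can be lifted to $\{\rho>b\}$ for every $b$.
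\end{lemma}

\begin{proof}
By Lemma \ref{lift} it suffices to pass one critical point $p$. We may assume that $\rho(p)=0>c$. Take Morse coordinates near $p$ in which $\rho=|y|^2-|x|^2$. Let $W\subset T_pM$ be a complex $2$-plane on which the Levi form is positive. By (\ref{levi}), the intersection of $W$ with the $x$-space contains no complex line, so its real dimension is at most $2$. Hence the $x$-space has real codimension at least $2$.

Given $\beta>0$, there is $\Lambda>1$ with the following property. For each $\eta>0$ there is a smooth function $\vartheta\geq0$ on $[0,\infty)$ such that
\begin{gather*}
\vartheta'=-1\text{ on }[0,\eta],\qquad -1<\vartheta'\le0\text{ on }(\eta,\infty),\\
\vartheta=0\text{ on }[\Lambda\eta,\infty),\qquad|s\vartheta''(s)|\le\beta .
\end{gather*}
Indeed, one takes for $\vartheta'$ a slowly varying function of $\log(s/\eta)$. Fix a cut-off function $0\le\chi(y)\le1$ with small support, equal to $1$ near $0$. For small $\eta$ put
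$$\tau=\rho-\chi(y)\vartheta(|x|^2)$$
in the chart, and $\tau=\rho$ outside it. Then $\rho-\Lambda\eta\le\tau\le\rho$.

The gradient of $\tau-\rho$ is $O(\sqrt{\Lambda\eta})$. Since $\vartheta'\le0$, its real Hessian is bounded below by $-4\beta-O(\sqrt{\Lambda\eta})$. Choose first $\beta$ and then $\eta$ small. By (\ref{levi}), $L_\tau$ still has at least two positive eigenvalues on $\{\rho>c\}$. The critical points of $\tau$ in the chart form the ball $\Gamma=\{y=0,\ |x|^2\le\eta\}$, on which $\tau=-\vartheta(0)$. So for a fixed small $b_0>0$, the function $\tau$ has no critical values in $(-\vartheta(0),b_0]$.

We claim that $\tau>-\vartheta(0)$ on $\{\rho>-\eta\}\setminus\Gamma$. At points of the chart with $|x|^2\le\eta$ we have $\tau\geq|y|^2-\vartheta(0)$ and $y\ne0$. At all other points
$$\tau\geq\rho-\vartheta(\eta)>-\eta-\vartheta(\eta)=-\vartheta(0).$$

Now lift the curve to $\{\rho>-\eta\}$ by Lemma \ref{lift}. Move its boundary off $\Gamma$ by Lemma \ref{general}(i). By the claim, Lemma \ref{lift} then lifts it to $\{\tau>b_0\}\subset\{\rho>b_0\}$. Replacing $\rho$ by $\tau$ costs at most $\Lambda\eta$ in the lower bound on $S$, and this is arbitrarily small.
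\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
Increase $c$ slightly and approximate $\rho$ in the fine $C^2$ topology, so that Lemma \ref{critical} applies. Let $K_0\subset S^\circ$ be compact and put $f_0=f$. By induction, choose $J$-curves $f_j$ with the same jets, and compact sets $K_j$ exhausting $S^\circ$, such that
\begin{gather*}
\rho\circ f_j>c+j\ \text{ on }S\setminus K_j,\qquad \rho\circ f_j>\rho\circ f_{j-1}-2^{-j}\ \text{ on }S,\\
|f_j-f_{j-1}|<\eps_j\ \text{ on }K_{j-1}.
\end{gather*}
If the $\eps_j$ are small and summable, the $f_j$ converge to a $J$-holomorphic map $\tilde f$ with the same jets, close to $f$ on $K_0$. Outside $K_j$ we have $\rho\circ\tilde f>c+j-1$, so $\tilde f$ is proper.

Under the additional hypotheses, Lemma \ref{general}(iii) with $V=0$ and Lemma \ref{general}(iv) make each $f_j$ an immersion, respectively an embedding. These properties pass to the limit on each compact set if the $\eps_j$ decrease fast enough. A proper injective immersion is an embedding.
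\end{proof}

\begin{corollary}\label{stein}
Let $(M,J)$ be Stein, $n\geq2$, and let $t\in T_pM$ be a nonzero vector.
\begin{itemize}
\item[(i)] For every $S$ there is a proper $J$-holomorphic immersion $S^\circ\to M$ which passes through $p$ and is tangent to $t$.
\item[(ii)] Let $\rho$ be a smooth strictly plurisubharmonic exhaustion function and let $c>\rho(p)$ be a regular value. There is a smooth immersion $u:\overline\D\to M$, $J$-holomorphic on $\D$, such that $u(0)=p$, $u'(0)$ is a positive multiple of $t$, $u(\D)\subset\{\rho<c\}$ and $u(b\D)\subset\{\rho=c\}$.
\end{itemize}
For $n\geq3$ both maps can be chosen to be embeddings.
\end{corollary}

\begin{proof}
For (i), fix $z_0\in S^\circ$ and put $Z=\{z_0\}$. Compose a small disc through $p$ in the direction $t$ with the function $\eps(z-z_0)$, and apply Theorem \ref{proper}.

For (ii), restrict the proper disc from (i) to a large closed subdisc. Make it transverse to $\{\rho=c\}$ by Lemma \ref{general}(ii), and call the result $f$. The component of $\{\rho\circ f<c\}$ containing $z_0$ is smoothly bounded. It is simply connected by the maximum principle. Compose $f$ with a suitably normalized Riemann map onto this component, which is a diffeomorphism up to the boundary.
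\end{proof}

For $n=2$, the existence of the discs in (ii) is the main result of \cite{CST}. In higher dimension A.-L.~Biolley \cite{Bi} obtained discs by Floer theory for subcritical exhaustion functions, without prescribing their direction.

Suppose that a manifold carries a strictly plurisubharmonic function. By \cite{DS}, every relatively compact Levi convex domain with $C^3$ boundary in it is Stein. So (i) also applies to all these weakly pseudoconvex domains.

\section{Plurisubharmonic envelopes: The disc formula}

An upper semicontinuous function on $M$ is {\it plurisubharmonic} if its composition with each $J$-disc is subharmonic or identically $-\infty$. For an upper semicontinuous function $\varphi:M\to[-\infty,\infty)$ put
$$\hat\varphi(p)=\inf\Big\{\frac1{2\pi}\int_0^{2\pi}\varphi(f(e^{i\theta}))\,d\theta:\ f\text{ is a $J$-disc},\ f(0)=p\Big\}.$$

\begin{theorem}\label{poletsky}
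On every almost complex manifold, $\hat\varphi$ is the largest plurisubharmonic minorant of $\varphi$.
\end{theorem}

The integrable case is the theorem of \cite{Po,Ro}, and the case $n=2$ is proved in \cite{Ku}. Given Theorem \ref{RH}, we can follow Poletsky's argument.

\begin{proof}
Constant discs show that $\hat\varphi\le\varphi$. Every plurisubharmonic minorant of $\varphi$ is at most $\hat\varphi$, by the sub-mean value inequality. It remains to show that $\hat\varphi$ is plurisubharmonic. If continuous functions $\varphi_j$ decrease to $\varphi$, then the $\hat\varphi_j$ decrease to $\hat\varphi$. So we may assume that $\varphi$ is continuous.

By Lemma \ref{general} with $Z=\emptyset$ and $Z'=\{0\}$, every $J$-disc belongs to a smooth family of $J$-discs parametrized by their centers. Hence $\hat\varphi$ is upper semicontinuous.

Let $f$ be a $J$-disc, and let $\psi>\hat\varphi\circ f$ be a continuous function on $b\D$. Using these families, divide $b\D$ into finitely many closed arcs, each carrying a smooth family of $J$-discs $g(z,\cdot)$ with
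$$g(z,0)=f(z),\qquad\frac1{2\pi}\int_0^{2\pi}\varphi(g(z,e^{is}))\,ds<\psi(z).$$
Replace $g(z,w)$ by $g(z,\chi(z)w)$, where $0\le\chi\le1$ is smooth, vanishes near the endpoints of the arcs, and equals $1$ off a set of small measure. The new family is smooth on the whole circle and stays in a compact set independent of $\chi$. If the exceptional set is small enough, the mean of $\varphi\circ g$ over $b\D\times b\D$ is less than the mean of $\psi$.

Apply Theorem \ref{RH} with $Z=\{0\}$ and $\zeta=z$. Since $f_N(0)=f(0)$,
$$\hat\varphi(f(0))\le\frac1{2\pi}\int_0^{2\pi}\varphi(g(e^{i\theta},e^{iN\theta}))\,d\theta+o(1).$$
The curves $(e^{i\theta},e^{iN\theta})$ equidistribute in the torus as $N\to\infty$. So $\hat\varphi(f(0))$ is less than the mean of $\psi$. Letting $\psi$ decrease to $\hat\varphi\circ f$, we obtain the sub-mean value inequality for every $J$-disc.
\end{proof}

\begin{corollary}
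Let $(M,J)$ be compact and connected, let $U\subset M$ be open and nonempty, and let $\eps>0$. Every point of $M$ is the center of a $J$-disc which maps all of $b\D$, except a set of length less than $\eps$, into $U$.
\end{corollary}

\begin{proof}
Take $\varphi=-1$ on $U$ and $\varphi=0$ elsewhere. By the maximum principle $\hat\varphi$ is constant, and it equals $-1$ on $U$.
\end{proof}

\section{Complete bounded curves and minimal surfaces}

An immersion of $S^\circ$ into a Riemannian manifold is {\it complete} if the induced metric is complete.

\begin{theorem}\label{complete}
Let $\Pi$ be a smooth map from $(M,J)$ to a Riemannian manifold. Suppose that $V=\ker d\Pi$ is a complex subbundle of $TM$ of complex corank at least $2$. Then every $J$-curve $f$ is a uniform limit on $S$ of continuous maps $u:S\to M$ such that $u$ is $J$-holomorphic on $S^\circ$ and $\Pi\circ u$ is a complete immersion of $S^\circ$.
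\end{theorem}

Taking $\Pi$ to be the identity, we obtain complete bounded $J$-holomorphic curves in every almost complex manifold with $n\geq2$. In $\C^n$ such curves were constructed on all bordered surfaces by A.~Alarc\'on and F.~Forstneri\v c \cite{AF}. As there, we use the idea of N.~Nadirashvili \cite{Na} of pushing the boundary orthogonally to its displacement.

\begin{proof}
Take $Z=\emptyset$. By Lemma \ref{general}(iii) we may assume that $\Pi\circ f$ is an immersion. Fix $z_0\in S^\circ$, a compact neighborhood $K$ of $f(S)$, and a complex complement $H$ of $V$. For a $J$-curve $u$ put $e(u)=\max_S|u-f|^2$. Let $\ell(u)$ be the infimum of the lengths of the images under $\Pi\circ u$ of paths from $z_0$ to $bS$.

We claim that there are $c_0,C_0>0$ with the following property for all small $r$. If $u(S)\subset K$ and $\Pi\circ u$ is an immersion, then there is a $J$-curve $\tilde u$ such that $\Pi\circ\tilde u$ is an immersion and
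\begin{equation}\label{step}
e(\tilde u)\le e(u)+C_0r^2,\qquad\ell(\tilde u)\geq\ell(u)+c_0r .
\end{equation}

Put $P=u-f$ on $bS$. The Hermitian form $r^2|t|^2-\langle P,t\rangle^2-\langle P,Jt\rangle^2$ has a positive eigenvalue on each fiber of $u^*H$, since $H$ has rank at least $2$. Choose $t(z)$ by Lemma \ref{select} and put $g(z,\cdot)=g_{u(z),t(z),r}$. By (\ref{small}), for $|w|\le1$ we have
$$|g(z,w)-f(z)|^2\le|P(z)|^2+O(r^2),\qquad|d_w(\Pi\circ g)|\geq5c_0r\,|dw|,$$
with constants independent of $u$. Let $u_N$ be the curves given by Theorem \ref{RH} for $u$ and $g$. Perturb them by at most $1/N$ so that the maps $\Pi\circ u_N$ are immersions. For large $N$ they satisfy the first inequality in (\ref{step}).

Consider a point $z$ of the collar with $1/4\le|\zeta^N|\le3/4$. Use $w=\zeta^N$ as a local coordinate on a disc of radius $1/8$ about this point. On this disc $u_N$ and $g(\pi(z),\cdot)$ are $J$-holomorphic and differ by $O(N^{-1/2})$. By interior regularity, $|d(\Pi\circ u_N)|\geq4c_0r|dw|$ at all such points when $N$ is large. Every path from $z_0$ to $bS$ crosses one of these rings, which contributes length at least $2c_0r$.

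Fix a small $\eta>0$. Before reaching the rings, the path must reach $\{\nu=\eta\}$. On $\{\nu\geq\eta\}$ the maps $\Pi\circ u_N$ converge in $C^1$ to the immersion $\Pi\circ u$. So this initial part has length at least $\ell(u)-O(\eta)-o(1)$. Taking $\eta$ small and then $N$ large proves (\ref{step}).

Starting from $f$, apply (\ref{step}) $k$ times with $r=k^{-3/4}$. For large $k$ all the curves stay in $K$, and the last one has $e\le C_0k^{-1/2}$ and $\ell\geq c_0k^{1/4}$. Thus $\ell$ can be made arbitrarily large by a uniformly small change.

Repeating this, we get $J$-curves $u_j$ with $\ell(u_j)>j$ which converge uniformly, as fast as we wish, to a map $u$ close to $f$. Choose compact sets $K_j$ exhausting $S^\circ$ such that, in the metric induced by $\Pi\circ u_j$, the distance from $z_0$ to $S\setminus K_j$ exceeds $j$. If the later changes are small enough, then $|d(\Pi\circ u)|\geq\frac12|d(\Pi\circ u_j)|$ on all tangent vectors over $K_j$. Hence $\Pi\circ u$ is a complete immersion.
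\end{proof}

Let $W$ be an oriented Riemannian manifold of dimension $2k$, and let $\Pi:M\to W$ be the bundle of positive orthogonal complex structures on $TW$. J.~Eells and S.~Salamon \cite{ES,Sa} studied a non-integrable almost complex structure $J$ on $M$ with the following properties. The bundle $\ker d\Pi$ is complex, of complex corank $k$. The projection of every $J$-holomorphic map from a Riemann surface is weakly conformal and harmonic. For $k=2$, every conformal minimal immersion is the projection of such a map, namely of its Gauss lift.

\begin{corollary}\label{minimal}
Let $W$ be a Riemannian manifold of even dimension at least four. For every $S$, each nonempty open subset of $W$ contains the image of a complete conformal minimal immersion of $S^\circ$ which extends continuously to $S$. If $W$ is oriented and four-dimensional, every conformal minimal immersion of a neighborhood of $S$ into $W$ is a uniform limit on $S$ of such maps.
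\end{corollary}

\begin{proof}
For the first assertion, replace $W$ by a small ball and apply Theorem \ref{complete} to a constant curve in its twistor space. For the second, apply it to the Gauss lift.
\end{proof}

For superminimal surfaces in self-dual Einstein four-manifolds, such an approximation theorem is due to F.~Forstneri\v c \cite{Fo}, who used the integrable twistor structure. Corollary \ref{minimal} needs no curvature assumption. Our method does not cover Riemannian manifolds of odd dimension.

\end{document}
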